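\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\ps}{\hat p}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title[The Potts model up to the order--disorder threshold]{No graph orders before the random regular graph: the Potts model up to the order--disorder threshold}
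\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On graphs of maximum degree $\Delta$, sampling from the $q$-state ferromagnetic Potts model is \#BIS-hard once the inverse temperature exceeds the order--disorder threshold $\beta_c(q,\Delta)$ of the random $\Delta$-regular graph. This hardness is built from graphs that have an ordered phase, which raises the question of whether some other graph of the same degree orders at a higher temperature.

We prove that none does. For every real $q>2$, every $\Delta\ge3$ and every $\beta<\beta_c(q,\Delta)$, on every graph of maximum degree $\Delta$, the two-point function of the random-cluster model has bounded operator norm, there is no giant component, and the energy has linear variance. The threshold is exact for all $q$ and $\Delta$. The proof dominates the random-cluster model by an integer-valued height function with positive definite interactions, whose mass vanishes precisely at $\beta_c(q,\Delta)$. We also give a deterministic approximation scheme for the partition function and a polynomial-time sampler at all $\beta<\beta_c(q,\Delta)$ for two families of graphs: (a) locally treelike graphs, with no randomness or expansion assumed, and (b) vertex-transitive graphs and their subgraphs.
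\end{abstract}

\maketitle

\section{Introduction}

The $q$-state ferromagnetic Potts model on a graph $G=(V,E)$ at inverse temperature $\beta>0$ weights a coloring $\sigma\in\{1,\dots,q\}^V$ by a factor $e^\beta$ for each monochromatic edge. It is equivalent~\cite{ES} to the random-cluster model, the distribution on edge sets $\omega\subseteq E$ given by
\begin{equation}\label{eq:rc}
\pi_G(\omega)=\frac1{Z_G}\,w^{|\omega|}q^{k(\omega)}\,,\qquad w=e^\beta-1=\frac p{1-p}\,,
\end{equation}
where $k(\omega)$ counts the connected components, or \emph{clusters}, of $(V,\omega)$. The two models have the same partition function $Z_G$, and coloring the clusters independently and uniformly turns a sample from $\pi_G$ into a Potts sample. Formula~\eqref{eq:rc} makes sense for real $q$, and we treat all $q>2$.

Approximating $Z_G$ is \#BIS-hard for integer $q\ge3$~\cite{GJ}, and the recent algorithm of Liu and Yin~\cite{LY} for arbitrary $n$-vertex graphs of bounded degree takes time $\exp(\widetilde O(n^{1/3}))$. Blanca and Gheissari~\cite{BG} asked which graph structures and temperatures are responsible for this difficulty. They proved that the Swendsen--Wang and random-cluster Glauber dynamics are fast at low temperature on two families of graphs with a strongly supercritical percolation phase. They also showed that subdividing edges moves an order--disorder transition, and the slowdown that comes with it, to arbitrarily low temperature.

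In this paper we determine how far such a transition can be moved in the opposite direction when the degree is at most $\Delta$. The natural benchmark is
\begin{equation}\label{eq:betac}
\beta_c(q,\Delta)=\log\frac{q-2}{(q-1)^{1-2/\Delta}-1}\,.
\end{equation}
The random $\Delta$-regular graph has a discontinuous transition at this point~\cite{GSVY,HJP,BBC}, and for integer $q\ge3$ the problem is \#BIS-hard on graphs of maximum degree $\Delta$ at every $\beta>\beta_c(q,\Delta)$~\cite{GSVY}.

Much less is known below $\beta_c(q,\Delta)$; see the discussion in~\cite{GS}. On general graphs, coupling arguments~\cite{BGP} stay within the tree uniqueness regime $\beta<\beta_u(q,\Delta)$, and polymer methods~\cite{CDKPR,CDFKPY} approach $\beta_c(q,\Delta)$ only when $q$ is large in terms of $\Delta$. The sharp results concern random regular graphs: see~\cite{BG21,BGPZ} for $\beta<\beta_u$ and~\cite{HJP,GGS,GS} for $\beta<\beta_c$. The interval $(\beta_u,\beta_c)$ is nonempty for all $q>2$, and it is difficult because the ordered phase is metastable there. Boundary conditions can sustain order on the tree, and the standard Markov chains are exponentially slow from a worst-case start~\cite{Meta}. Moreover, the value~\eqref{eq:betac} is found by comparing two Bethe free energies, and neither of these is the correct free energy on a graph with short cycles. It is therefore not clear a priori that $\beta_c(q,\Delta)$ has any meaning on a general graph.

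\subsection{General graphs}
Our main result is that no graph orders before the random regular graph does. Let $\cC_x$ be the cluster of $x$, and let $\tau_G$ be the matrix with entries $\tau_G(x,y)=\pi_G(y\in\cC_x)$. For integer $q$, it is a multiple of the spin correlation matrix of the Potts model. Set
\begin{equation}\label{eq:eta}
\eta=\min\Big\{1,\ \log(q-1)-\frac\Delta2\log\frac{1+w}{1+w/(q-1)}\Big\}\,.
\end{equation}
Solving for $w$ shows that $\eta>0$ if and only if $\beta<\beta_c(q,\Delta)$.

\begin{theorem}\label{thm:main}
Let $q>2$, $\Delta\ge3$ and $\beta<\beta_c(q,\Delta)$, and let $\chi=1+q/(2\eta^2)$. For every graph $G$ on $n$ vertices with maximum degree at most $\Delta$:
\begin{enumerate}
\item The $\ell^2$ operator norm of $\tau_G$ is at most $\chi$. In particular, $\frac1n\sum_x\E|\cC_x|\le\chi$.
\item For every nonempty $B\subseteq V$ and $t>0$, the probability that some cluster has at least $t$ vertices in $B$ is at most $q\exp(-\eta^2t^2/(8|B|))$.
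\item The number of open edges satisfies $\Var|\omega|\le\chi\Delta^2n$.
\end{enumerate}
If instead $\beta>\beta_c(q,\Delta)$, then $\frac1n\sum_x\E|\cC_x|\to\infty$ along every sequence of $\Delta$-regular graphs whose girth tends to infinity.
\end{theorem}

Item (2) excludes a giant component, and item (3) excludes the coexistence of two phases with different energy densities. Thus the ordered phases and discontinuous transitions behind the hardness results of~\cite{GJ,GSVY} and the slow mixing examples of~\cite{BG} do not exist below $\beta_c(q,\Delta)$ on graphs of maximum degree $\Delta$.

The theorem also bounds the critical points of infinite graphs.

\begin{cor}\label{cor:infinite}
Let $\mathbb G$ be an infinite, amenable, vertex-transitive graph of degree $\Delta\ge3$. If $q>2$ and $\beta<\beta_c(q,\Delta)$, then $\E|\cC_x|\le\chi$ under the free random-cluster measure on $\mathbb G$. Hence the critical inverse temperature of $\mathbb G$ is at least $\beta_c(q,\Delta)$.
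\end{cor}

On $\Z^2$ this says that the critical value of $w$ is at least $\sqrt{q-1}$, while the exact value is $\sqrt q$~\cite{BDC}. The inequality behind Theorem~\ref{thm:main} allows edge-dependent couplings and unbounded degrees. In that generality it shows that no ferromagnet orders before the mean-field model: see Remark~\ref{rem:meanfield}.

\subsection{Locally treelike and transitive graphs}
We turn to algorithms. The following class is the one considered in~\cite{BG}. We write $B_L(x)$ for the ball of radius $L$ around $x$.

\begin{definition}
A graph is \emph{$(K,L)$-locally treelike} if the subgraph induced by each ball $B_L(x)$ has at most $K$ more edges than its spanning trees.
\end{definition}

\begin{theorem}\label{thm:alg}
Fix $q>2$, $\Delta\ge3$, $\beta<\beta_c(q,\Delta)$ and $K\ge0$. There exist $L$ and $c>0$ for which the following holds. Let $G$ be a graph on $n$ vertices with maximum degree at most $\Delta$, and suppose that either
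\begin{enumerate}
\item[(a)] $G$ is $(K,L)$-locally treelike, or
\item[(b)] $G$ is a subgraph of a finite or amenable vertex-transitive graph of degree at most $\Delta$.
\end{enumerate}
Then $\pi_G(|\cC_x|\ge k)\le3e^{-ck}$ for all $x$ and $k$. Moreover, for every $\varepsilon\in(0,1)$:
\begin{enumerate}
\item A deterministic algorithm computes $Z_G$ within a factor $e^{\pm\varepsilon}$ in time $\mathrm{poly}(n/\varepsilon)$.
\item A randomized algorithm samples from $\pi_G$ within total variation distance $\varepsilon$ in time $\mathrm{poly}(n/\varepsilon)$. For integer $q$, the same holds for the Potts model.
\end{enumerate}
\end{theorem}

For the running times we take $q$ and $w$ to be rational. Case (a) includes all graphs whose girth exceeds a constant depending on $q,\Delta,\beta$.

\begin{remark}\label{rem:open}
We do not obtain an algorithm for \emph{all} graphs of maximum degree $\Delta$ up to $\beta_c(q,\Delta)$. By Propositions~\ref{prop:boot} and~\ref{prop:alg}, it would suffice to bound $\max_x\E|\cC_x|$, which is the $\ell^\infty$ operator norm of $\tau_G$. Theorem~\ref{thm:main} bounds the $\ell^2$ norm, and this leaves room for a sparse set of exceptional vertices.
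\end{remark}

\subsection{Proof ideas}
Write $r=q-1$.

\subsubsection{Removing one color}
Ignore the cycles formed by all colors other than the first. The vertices of the first color then form an Ising model, whose external field on a $\Delta$-regular graph changes sign at $\beta_c(q,\Delta)$. This is the rank-two approximation of Bencs, Borb\'enyi and Csikv\'ari~\cite{BBC}. We observe that the neglected factor is monotone, so the Ising model stochastically dominates the true color class on every graph. This comparison suffices for locally treelike graphs. In the presence of short cycles it loses too much, since it discards the symmetry between the colors.

\subsubsection{A height function}
We therefore iterate the comparison. We replace the first color by a rescaled copy of $r$ colors, then do the same to one of those, and so on. We treat the second color in the same way. The result is a height function $\varphi:V\to\Z$, where the sign records one of the two original colors and $|\varphi|$ records the depth of the iteration. Each replacement is exact on trees and only increases connectivity on other graphs.

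The limit has a symmetry that the Potts model lacks. Its interaction depends only on height differences, apart from a mass term that is at most $e^{-\eta|\varphi_v|}$ at each vertex. The interaction is also positive definite. A Fourier argument in the spirit of Fr\"ohlich and Park~\cite{FP} then bounds the response of the signs to an external field in terms of the mass alone.

\subsubsection{From cluster sizes to algorithms}
A differential inequality of Hutchcroft~\cite{Hut}, which builds on~\cite{DRT}, upgrades our cluster bounds to exponential tails. We then estimate ratios of partition functions with a linear program that searches over local couplings, a method introduced by Moitra~\cite{Moi} and developed for spin systems in~\cite{CFGZZ}. In our setting a one-sided program is enough. It needs no control of correlations under arbitrary boundary conditions, which is unavailable beyond $\beta_u$.

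\section{Notation and preliminaries}\label{sec:prelim}

For $U\subseteq V$, let $E(U)$ be the set of edges with both endpoints in $U$. A subgraph is a pair $(U,A)$ with $A\subseteq E(U)$. We write $k(U,A)$ for its number of components and
\[
\cyc(U,A)=|A|-|U|+k(U,A)
\]
for its cycle rank, which is nondecreasing in $U$ and $A$.

\subsection{The random-cluster model}
In Sections~\ref{sec:height} and~\ref{sec:general} we allow edge-dependent weights $w_e>0$, and we write $w^A=\prod_{e\in A}w_e$. For $t>0$, set
\[
Z_U(t)=\sum_{A\subseteq E(U)}w^A\,t^{k(U,A)}\,,\qquad Z_\emptyset(t)=1\,.
\]
We use the following standard facts for $q\ge1$~\cite[Chapters 2--4]{Gri}.
\begin{itemize}
\item Given all other edges, $e$ is open with probability $p$ if its endpoints are connected without $e$, and with probability $\ps=w/(q+w)$ otherwise.
\item The measure $\pi_G$ is monotonic: conditioned on the states of any set of edges, the law of the rest is stochastically increasing in those states. In particular, it satisfies the FKG inequality.
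\item The measure $\pi_G$ is stochastically increasing in $w$, and it dominates $\pi_H$ for every subgraph $H$ of $G$.
\end{itemize}
At $\beta=\beta_c(q,\Delta)$, a direct computation gives $\ps=\sinh(a)/\sinh((\Delta-1)a)$ with $a=(\log r)/\Delta$. Hence
\begin{equation}\label{eq:phat}
(\Delta-1)\ps<1\qquad\text{for all }\beta\le\beta_c(q,\Delta)\,.
\end{equation}

\subsection{An exploration coupling}\label{subsec:coupling}
Fix a graph $H$, an ordering of its edges, and an edge $e=uv$. Let $E'=E(H)\setminus\{e\}$. Let $\pi^1$ and $\pi^0$ be the laws of $\omega\cap E'$ under $\pi_H$ given that $e$ is open and closed, respectively.

A \emph{state} is a triple $s=(F,a,b)$ with $F\subseteq E'$ and $a\ge b$ in $\{0,1\}^F$. Let $U(s)$ be the vertex set of the cluster of $u$ formed by $e$ and the edges open in $a$. The state is \emph{finished} if no edge of $E'\setminus F$ meets $U(s)$. Otherwise, let $f$ be the first such edge. Then $s$ has three children $s_{11},s_{10},s_{00}$, obtained by adding $f$ to $F$ with $(a_f,b_f)=(1,1),(1,0),(0,0)$.

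Start from the empty state $\varnothing$, and move to these children with probabilities
\begin{equation}\label{eq:coupling}
\pi^0(\omega_f=1\mid b)\,,\qquad\pi^1(\omega_f=1\mid a)-\pi^0(\omega_f=1\mid b)\,,\qquad\pi^1(\omega_f=0\mid a)\,.
\end{equation}
These are nonnegative by monotonicity. When a finished state is reached, $F$ is the set of all edges of $E'$ that meet $U(s)$, and those that leave $U(s)$ are closed in both $a$ and $b$. Both conditional laws of the remaining edges are then $\pi_{H-U(s)}$, and we sample those edges identically.

This couples $\pi^1$ and $\pi^0$ so that they differ only on open edges of the cluster of $e$ in the upper configuration. Choosing an endpoint $u_f$ for each edge $f$, we deduce for $f\neq e$ that
\begin{equation}\label{eq:cov}
\Cov(\omega_e,\omega_f)\le\pi_H(\omega_e=1)\big(\pi^1(\omega_f=1)-\pi^0(\omega_f=1)\big)\le\tau_H(u_e,u_f)\,.
\end{equation}
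The bound $\Cov(\omega_e,\omega_f)\le\tau_H(u_e,u_f)$ is trivial for $f=e$.

\section{A height function that dominates the random-cluster model}\label{sec:height}

In this section and the next, $G$ is any finite graph, $q>2$ and $r=q-1$. Define
\[
\gamma_e=\frac{1+w_e}{1+w_e/r}\in(1,r)\,,\qquad\lambda_v=\frac1r\prod_{e\ni v}\gamma_e^{1/2}\,.
\]
We assume that for some $\eta>0$,
\begin{equation}\label{eq:mass}
\lambda_v\le e^{-\eta}\qquad\text{for all }v\in V\,.
\end{equation}
In the setting of Theorem~\ref{thm:main}, this holds with $\eta$ as in~\eqref{eq:eta}.

\subsection{The height function}
Give each $\varphi\in\Z^V$ the weight
\begin{equation}\label{eq:W}
W(\varphi)=\prod_{v\in V}\lambda_v^{|\varphi_v|}\prod_{uv\in E}\gamma_{uv}^{-|\varphi_u-\varphi_v|/2}\prod_{j\in\Z}Z_{\varphi^{-1}(j)}(q-2)\,.
\end{equation}
The last product takes finitely many values, all positive, so $W$ is summable by~\eqref{eq:mass}. We write $\langle\cdot\rangle$ for expectation under the probability measure proportional to $W$.

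For $h\in[0,1]^V$, define
\begin{equation}\label{eq:Phi}
\Phi_h(\omega)=\prod_{\cC}\frac1q\Big(q-2+\prod_{v\in\cC}(1+h_v)+\prod_{v\in\cC}(1-h_v)\Big)\,,
\end{equation}
where $\cC$ runs over the clusters of $\omega$. For integer $q$, $\E\,\Phi_h$ is the Potts expectation of $\prod_v(1+h_v\mathbf 1\{\sigma_v=1\}-h_v\mathbf 1\{\sigma_v=2\})$. The main result of this section is the following comparison.

\begin{proposition}\label{prop:dom}
For every $h\in[0,1]^V$, we have $\E\,\Phi_h\le\big\langle\prod_v(1+h_v\sgn\varphi_v)\big\rangle$.
\end{proposition}

\subsection{Increasing cluster weights}

\begin{definition}
Let $\cF$ be the class of functions $f$ on subgraphs $(U,A)$ of $G$ such that $f(U,A)$ is the product of $f(\cC)$ over the components $\cC$ of $(U,A)$, $f$ equals $1$ on single vertices, and $f(U,A)$ is nondecreasing in $A$.
\end{definition}

Every $f\in\cF$ satisfies $f\ge1$. The class is closed under products and finite pointwise limits, and it contains $r^{\cyc}$.

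\begin{lemma}\label{lem:mix}
If $f\in\cF$ and $a\in[0,1]$, then $M_af(U,A):=\prod_{\cC}(1-a+af(\cC))$ belongs to $\cF$.
\end{lemma}

\begin{proof}
Only monotonicity needs proof. An edge added inside a component $\cC$ does not decrease $f(\cC)$. If an edge merges $\cC_1$ and $\cC_2$ into $\cC$, then $f(\cC)\ge f(\cC_1)f(\cC_2)$. It remains to note that for $s,t\ge1$,
\begin{equation}\label{eq:cheb}
(1-a+ast)-(1-a+as)(1-a+at)=a(1-a)(s-1)(t-1)\ge0\,.\qedhere
\end{equation}
\end{proof}

For $U\subseteq V$, define
\begin{equation}\label{eq:Y}
Y(U)=\sum_{\varphi\in\{1,2,\dots\}^U}\ \prod_{v\in U}r^{-\varphi_v}\prod_{uv\in E(U)}\gamma_{uv}^{\varphi_u\wedge\varphi_v}\prod_{j\ge1}Z_{\varphi^{-1}(j)}(q-2)\,.
\end{equation}
This will be the weight of $U$ as the set of positive heights. The weight of $U$ as a single Potts color class is $Z_U(1)=\sum_Aw^A$. The next lemma says that the two differ by an increasing cluster weight.

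\begin{lemma}\label{lem:f}
There exists $f\in\cF$ such that $Y(U)=\sum_{A\subseteq E(U)}w^Af(U,A)$ for all $U\subseteq V$.
\end{lemma}

\begin{proof}
Let $Y_0(U)=Z_U(1)$, and define recursively
\begin{equation}\label{eq:rec}
Y_{L+1}(U)=r^{-|U|}\prod_{e\in E(U)}\gamma_e\sum_{U'\subseteq U}Y_L(U')\,Z_{U\setminus U'}(q-2)\,.
\end{equation}

We first show that $Y_L\to Y$. By induction on $L$, with $U'=\{\varphi\ge2\}$,
\[
Y_L(U)=\sum_{\varphi\in\{1,\dots,L+1\}^U}\ \prod_{v\in U}r^{-(\varphi_v\wedge L)}\prod_{uv\in E(U)}\gamma_{uv}^{\varphi_u\wedge\varphi_v\wedge L}\ Z_{\varphi^{-1}(L+1)}(1)\prod_{j=1}^LZ_{\varphi^{-1}(j)}(q-2)\,.
\]
The terms with $\max\varphi\le L$ are terms of~\eqref{eq:Y}. A minimum of two numbers is at most their average, so the first two products together are at most $\prod_v\lambda_v^{\varphi_v\wedge L}$. The terms with $\max\varphi=L+1$ therefore contribute $O((L+1)^{|U|}e^{-\eta L})$, with a constant independent of $L$. The same bound shows that $Y(U)<\infty$. Hence $Y_L(U)\to Y(U)$.

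Next we express~\eqref{eq:rec} as a map on $\cF$. For $f\in\cF$, let $f^\sharp=r^{\cyc}M_{1/r}f$, which is in $\cF$ by Lemma~\ref{lem:mix}. Let
\[
Tf(U,A)=\E\,f^\sharp(U,A')\,,
\]
where $A'$ keeps each $e\in A$ independently with probability $\theta_e=\gamma_e/r<1$. Then $Tf\in\cF$: it factorizes by independence, and it is nondecreasing because the thinnings can be coupled monotonically.

Suppose that $Y_L(U)=\sum_Aw^Af(U,A)$ for all $U$. In the sum in~\eqref{eq:rec}, let $A'$ be the union of the edge sets chosen in $U'$ and in $U\setminus U'$. Each component of $(U,A')$ lies in one of these two sets. Since $q-2=r-1$,
\[
\sum_{U'\subseteq U}Y_L(U')Z_{U\setminus U'}(q-2)=\sum_{A'\subseteq E(U)}w^{A'}\prod_{\cC}\big(f(\cC)+r-1\big)=r^{|U|}\sum_{A'\subseteq E(U)}r^{-|A'|}w^{A'}f^\sharp(U,A')\,.
\]
The last step uses $k(U,A')-\cyc(U,A')=|U|-|A'|$. The definition of $\gamma_e$ is equivalent to $\gamma_e=1+w_e(1-\theta_e)$. Therefore
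\[
Y_{L+1}(U)=\sum_{A'\subseteq E(U)}f^\sharp(U,A')\prod_{e\in A'}w_e\theta_e\prod_{e\in E(U)\setminus A'}\big(1+w_e(1-\theta_e)\big)=\sum_{A\subseteq E(U)}w^A\,Tf(U,A)\,,
\]
where we expanded the last product.

By induction, $Y_L(U)=\sum_Aw^A\,(T^L\mathbf 1)(U,A)$, where $\mathbf 1$ is the constant function. The map $T$ preserves pointwise order and $T\mathbf 1\ge\mathbf 1$, so $T^L\mathbf 1$ increases with $L$. It is bounded because $Y_L$ converges. Its limit is the required $f$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dom}]
Substitute the definition of $\lambda_v$ in~\eqref{eq:W}. The exponent of $\gamma_{uv}$ becomes $(|\varphi_u|+|\varphi_v|-|\varphi_u-\varphi_v|)/2$. This equals $|\varphi_u|\wedge|\varphi_v|$ if $\varphi_u\varphi_v>0$, and it vanishes otherwise. So the height functions that are positive on $U_+$, zero on $U_0$ and negative on $U_-$ have total weight $Y(U_+)\,Z_{U_0}(q-2)\,Y(U_-)$.

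For a connected subgraph $\cC$, let
\[
g(\cC)=\frac12\Big(\prod_{v\in\cC}(1+h_v)+\prod_{v\in\cC}(1-h_v)\Big)=\sum_{I\subseteq V(\cC),\ |I|\text{ even}}\ \prod_{v\in I}h_v\,,
\]
and extend $g$ multiplicatively over components. The second expression shows that $g\in\cF$. Note that $\Phi_h=M_{2/q}g$.

Expand $Y(U_\pm)$ by Lemma~\ref{lem:f}, and sum over the sign of each cluster. This gives
\[
\sum_\varphi W(\varphi)\prod_v(1+h_v\sgn\varphi_v)=\sum_{\omega\subseteq E}w^\omega\prod_{\cC}\big(q-2+2f(\cC)g(\cC)\big)=Z_G\,\E\big[M_{2/q}(fg)\big]\,.
\]
Taking $h=0$ gives $\sum_\varphi W(\varphi)=Z_G\,\E[M_{2/q}f]$. By~\eqref{eq:cheb}, $M_{2/q}(fg)\ge(M_{2/q}f)\,\Phi_h$. Both factors are increasing by Lemma~\ref{lem:mix}, so the FKG inequality yields
\[
\Big\langle\prod_v(1+h_v\sgn\varphi_v)\Big\rangle\ge\frac{\E[(M_{2/q}f)\,\Phi_h]}{\E[M_{2/q}f]}\ge\E\,\Phi_h\,.\qedhere
\]
\end{proof}

\section{Absence of order on general graphs}\label{sec:general}

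We now use the positive definiteness of~\eqref{eq:W} to prove the inequality from which Theorem~\ref{thm:main} follows.

\begin{theorem}\label{thm:gauss}
Let $q>2$, and let $G$ be a finite graph whose edge weights satisfy~\eqref{eq:mass}. Then for all $h\in[0,1]^V$,
\[
\E\,\Phi_h\le\prod_{v\in V}\Big(1+\frac{h_v^2}{\sinh^2\eta}\Big)^{1/2}\le\exp\Big(\frac{\|h\|_2^2}{2\eta^2}\Big)\,.
\]
\end{theorem}

\begin{proof}
Write $W(\varphi)=\Psi(\varphi)\prod_v\lambda_v^{|\varphi_v|}$. Expanding the partition functions of the level sets gives
\[
\Psi(\varphi)=\sum_{A\subseteq E}w^A(q-2)^{k(V,A)}\prod_{uv\in A}\mathbf 1\{\varphi_u=\varphi_v\}\prod_{uv\in E}\gamma_{uv}^{-|\varphi_u-\varphi_v|/2}\,.
\]
On $\Z$, the function $\mathbf 1\{j=0\}$ is the Fourier transform of the uniform measure on the circle. For $\gamma>1$, the function $\gamma^{-|j|/2}$ is the Fourier transform of a Poisson kernel. Since the coefficients $w^A(q-2)^{k(V,A)}$ are positive, there is a finite positive measure $m$ on $(\mathbb R/2\pi\Z)^V$ such that $\Psi(\varphi)=\int e^{i\xi\cdot\varphi}\,dm(\xi)$. Fubini's theorem gives
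\[
\sum_\varphi W(\varphi)\prod_v(1+h_v\sgn\varphi_v)=\int\prod_vP_{\lambda_v,h_v}(\xi_v)\,dm(\xi)\,,
\]
where
\[
P_{\lambda,a}(\xi)=\sum_{j\in\Z}\lambda^{|j|}(1+a\sgn j)\,e^{ij\xi}=\frac{1-\lambda^2+2ia\lambda\sin\xi}{|1-\lambda e^{i\xi}|^2}\,.
\]
We have $P_{\lambda,0}>0$, and $2\lambda/(1-\lambda^2)\le1/\sinh\eta$ for $\lambda\le e^{-\eta}$. Hence
\[
|P_{\lambda,a}(\xi)|\le\Big(1+\frac{a^2}{\sinh^2\eta}\Big)^{1/2}P_{\lambda,0}(\xi)\,.
\]
Insert this bound in the integral and divide by $\sum_\varphi W(\varphi)=\int\prod_vP_{\lambda_v,0}(\xi_v)\,dm(\xi)$. Proposition~\ref{prop:dom} then gives the first inequality. The second follows from $\sinh\eta\ge\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For item (1), fix $h\ge0$ and apply Theorem~\ref{thm:gauss} to $\delta h$ as $\delta\to0$. By~\eqref{eq:Phi},
\[
\E\,\Phi_{\delta h}=1+\frac{\delta^2}q\sum_{x\ne y}h_xh_y\,\tau_G(x,y)+O(\delta^4)\,,
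\]
where the sum is over ordered pairs. Comparing the terms of order $\delta^2$ gives $h^{\mathsf T}\tau_Gh\le\chi\|h\|_2^2$. Since $\tau_G$ is symmetric with nonnegative entries, its norm is attained on a nonnegative vector, and so it is at most $\chi$.

For item (2), we may assume $t\le|B|$. Take $h=a\mathbf 1_B$ with $a=\eta^2t/(2|B|)\le1/2$. Every factor in~\eqref{eq:Phi} is at least $1$, and a cluster with at least $t$ vertices in $B$ contributes at least $(1+a)^t/q\ge e^{at/2}/q$. By Markov's inequality, the probability in question is at most
\[
q\exp\Big(-\frac{at}2+\frac{a^2|B|}{2\eta^2}\Big)=q\exp\Big(-\frac{\eta^2t^2}{8|B|}\Big)\,.
\]

For item (3), let $d_x\le\Delta$ be the number of edges $f$ with $u_f=x$. By~\eqref{eq:cov} and item (1), $\Var|\omega|\le d^{\mathsf T}\tau_Gd\le\chi\Delta^2n$.

Finally, let $\beta>\beta_c(q,\Delta)$. Bencs, Borb\'enyi and Csikv\'ari~\cite{BBC} proved that, along $\Delta$-regular graphs whose girth tends to infinity, $\frac1n\log Z_G$ then converges to a limit strictly larger than $\log q+\frac\Delta2\log(1+w/q)$. Suppose that $\frac1n\sum_x\E|\cC_x|$ stays bounded along a subsequence. By monotonicity, the same bound holds at all smaller values of $w$. If the endpoints of $e$ are connected without $e$, their cluster has at least as many vertices as the girth. By Markov's inequality, the expected number of such edges is $o(n)$. Therefore
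\[
\frac d{dw}\log Z_G=\frac{\E|\omega|}w=\frac{|E|}{q+w}+o(n)\,,
\]
uniformly over these values of $w$. Integrating from $0$ gives $\frac1n\log Z_G\to\log q+\frac\Delta2\log(1+w/q)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:infinite}]
The free measure is the increasing limit of the measures on finite subgraphs. So its two-point function $\tau$ satisfies $\sum_{x,y\in F}\tau(x,y)\le\chi|F|$ for every finite set $F$. Fix $R$. Along a F{\o}lner sequence, the fraction of $x\in F$ with $B_R(x)\subseteq F$ tends to one. By transitivity, $\sum_{y\in B_R(x)}\tau(x,y)\le\chi$. Let $R\to\infty$.
\end{proof}

\begin{remark}\label{rem:meanfield}
Let $w_e=e^{\beta_e}-1$ for arbitrary couplings $\beta_e>0$. Convexity gives $1+w_e/r\ge e^{\beta_e/r}$, so $\log\gamma_e\le(1-1/r)\beta_e$. Hence~\eqref{eq:mass} holds whenever
\[
\max_v\sum_{e\ni v}\beta_e<\frac{2(q-1)}{q-2}\log(q-1)\,,
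\]
with $\eta\in(0,1]$ depending only on $q$ and the gap in this inequality. Items (1) and (2) of Theorem~\ref{thm:main} then follow as above, with no bound on the degrees. The right-hand side is the critical point of the mean-field model~\cite{BGJ}.
\end{remark}

\section{Exponential tails on locally treelike and transitive graphs}\label{sec:tails}

From now on all edges have the same weight $w$. We first reduce exponential tails to an estimate at a single scale, and then verify that estimate on locally treelike graphs.

\subsection{A finite-size criterion}
Parametrize $\pi_G$ by $t=\log w$. For real $k\ge1$, let
\[
\psi_t(k)=\max_x\pi_G(|\cC_x|\ge k)\,,\qquad\Theta_t(k)=\max_x\E\big[1\wedge(|\cC_x|/k)\big]\,.
\]
Both are nondecreasing in $t$ and nonincreasing in $k$, and
\begin{equation}\label{eq:theta}
\Theta_t(k')\le k/k'+\psi_t(k)\,.
\end{equation}

We use the following inequality of Hutchcroft, which holds for monotonic measures on arbitrary graphs (\cite[Proposition 3.1]{Hut} with $\lambda=1$, combined with $1-e^{-z}\le1\wedge z$). There is a universal $c_0>0$ such that, for all $x$ and $k$,
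\[
\sum_e\Cov\big(\mathbf 1\{|\cC_x|\ge k\},\omega_e\big)\ge\Big(\frac{c_0}{\Theta_t(k)}-1\Big)\pi_G(|\cC_x|\ge k)\,.
\]
The left-hand side is the derivative of $\pi_G(|\cC_x|\ge k)$ in $t$. Integrating, we get for $\delta\in(0,1]$ that
\begin{equation}\label{eq:hut}
\psi_{t-\delta}(k)\le\exp\big(1-c_0\delta/\Theta_t(k)\big)\,.
\end{equation}

\begin{proposition}\label{prop:boot}
For every $\delta\in(0,1]$ there exists $\varepsilon_0(\delta)>0$ such that the following holds on every finite graph. If $\Theta_t(k_0)\le\varepsilon_0$, then $\psi_{t-3\delta}(k)\le3e^{-ck}$ for all $k$, where $c=c(\delta,k_0)>0$.
\end{proposition}

\begin{proof}
Choose $\varepsilon_0\le1/e$ so small that
\[
\exp\Big(1-\frac{c_0\delta}{2z\log(1/z)}\Big)\le\frac{z^2}2\qquad\text{for all }z\in(0,\varepsilon_0]\,.
\]
Set $\varepsilon_{j+1}=\varepsilon_j^2$, $k_{j+1}=2k_j/\varepsilon_{j+1}$ and $t_j=t-\delta(1-2^{-j})$.

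We claim that $\Theta_{t_j}(k_j)\le\varepsilon_j$ for all $j$. This holds for $j=0$. Suppose it holds for $j$. Since $2^j\le\log(1/\varepsilon_j)$, inequality~\eqref{eq:hut} gives $\psi_{t_{j+1}}(k_j)\le\varepsilon_{j+1}/2$. Then~\eqref{eq:theta} gives the claim for $j+1$.

We have $k_j\le k_02^j\varepsilon_j^{-2}\le k_0\varepsilon_j^{-3}$. So for $k_j\le k\le k_{j+1}$,
\[
\Theta_{t-\delta}(k)\le\varepsilon_j\le(k_0/k_{j+1})^{1/6}\le(k_0/k)^{1/6}\,.
\]
By~\eqref{eq:hut}, $\psi_{t-2\delta}(k)$ decays as a stretched exponential. Hence $\Theta_{t-2\delta}(k)\le C/k$ for some $C=C(\delta,k_0)$, and one more application of~\eqref{eq:hut} completes the proof.
\end{proof}

\subsection{Domination by an Ising model}
Color each cluster red independently with probability $1/q$, and let $\mu_G$ be the law of the set $S$ of red vertices. Then
\[
\mu_G(S)\propto Z_S(1)\,Z_{V\setminus S}(r)\,,
\]
and given $S$, the edges of $E(S)$ are open independently with probability $p$. The rank-two approximation of $\mu_G$ is
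\[
\nu_G(S)\propto(1+w)^{|E(S)|}\,r^{|V\setminus S|}\,(1+w/r)^{|E(V\setminus S)|}\,.
\]
Let $s_v=-1$ for $v\in S$ and $s_v=+1$ otherwise. Then $\nu_G$ is the ferromagnetic Ising measure proportional to $\exp(J\sum_{uv\in E}s_us_v+\sum_vH_vs_v)$, where
\[
e^{4J}=(1+w)(1+w/r)\,,\qquad H_v=-\tfrac12\log\lambda_v\ge\eta/2\,.
\]

Let $N(U)=\E\,r^{\cyc(U,A)}$, where $A$ keeps each edge of $E(U)$ independently with probability $w/(r+w)$. Since $Z_U(r)=r^{|U|}(1+w/r)^{|E(U)|}N(U)$, we have
\begin{equation}\label{eq:tilt}
\mu_G(S)\propto\nu_G(S)\,N(V\setminus S)\,.
\end{equation}
The function $N$ is increasing, so the FKG inequality for $\nu_G$ shows that $\nu_G$ stochastically dominates $\mu_G$.

The next lemma is an argument of Dembo and Montanari~\cite{DM} for trees. It works on any graph, and we include the proof.

\begin{lemma}\label{lem:ghs}
Let $M=2\Delta J/\eta$. For every $y\in V$ and integer $R\ge1$,
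\[
\nu_G(y\in S)-\nu_G\big(y\in S\mid S\subseteq B_R(y)\big)\le M/R\,.
\]
\end{lemma}

\begin{proof}
Let $m$ be the mean of $s_y$ under $\nu_G$. Let $m_j^+$ and $m_j^0$ be its means in the Ising model on $B_j(y)$ with the same fields, under plus and free boundary conditions. By Griffiths' inequalities, $m_j^+$ is nonincreasing in $j$, and $0\le m_j^0\le m\le m_j^+$.

In the free model on $B_j(y)$, multiply the fields at distance exactly $j$ from $y$ by $z\ge0$, and let $\phi(z)$ be the resulting mean of $s_y$. Then $\phi(1)=m_j^0$. Griffiths' inequalities give $\phi(0)\ge m_{j-1}^0$. They also give $m_j^+\le\phi(1+M)$, because the plus boundary adds a field of at most $\Delta J\le MH_v$ at each such vertex. By the GHS inequality~\cite{GHS}, $\phi$ is concave. Therefore, for $1\le j\le R$,
\[
m_R^+-m\le m_j^+-m_j^0\le M(m_j^0-m_{j-1}^0)\,.
\]
Summing over $j$ gives $m_R^+-m\le M/R$. The difference in the statement is $(m_R^+-m)/2$.
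\end{proof}

\begin{proposition}\label{prop:treelike}
Let $q>2$ and $\beta<\beta_c(q,\Delta)$. There exists $C=C(q,\Delta,\beta)$ such that every $(K,L)$-locally treelike graph of maximum degree at most $\Delta$ satisfies, for all $x$ and all integers $1\le k<L$,
\[
\pi_G(|\cC_x|\ge k)\le C\Big(\frac{q^{2K}}k+\frac{\Delta^k}{L-k}\Big)\,.
\]
\end{proposition}

\begin{proof}
Let $D(S)$ be the probability that $x\in S$ and that, in $p$-percolation on $E(S)$, the cluster of $x$ has at least $k$ vertices. This is an increasing function of $S\cap B_k(x)$, and
\[
\pi_G(|\cC_x|\ge k)=q\,\mu_G(D)\le q\,\nu_G(D)\,.
\]

Let $\nu'=\nu_G(\,\cdot\mid S\subseteq B_L(x))$. By FKG, $\nu'$ is dominated by $\nu_G$. For each $y\in B_k(x)$, it dominates $\nu_G(\,\cdot\mid S\subseteq B_{L-k}(y))$. Couple $\nu'$ and $\nu_G$ monotonically and apply Lemma~\ref{lem:ghs} to each such $y$. This gives
\[
\nu_G(D)\le\nu'(D)+\frac{M\,|B_k(x)|}{L-k}\,.
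\]

Let $B$ be the subgraph induced by $B_L(x)$. The measure $\nu'$ is $\nu_B$ reweighted by a factor $1+w/r$ for each edge that leaves $B$ from a vertex not in $S$. This reweighting is decreasing in $S$, so $\nu'(D)\le\nu_B(D)$.

The cycle rank of $B$ is at most $K$, so $1\le N\le r^K$ on subsets of $B$. By~\eqref{eq:tilt} applied to $B$,
\[
q\,\nu_B(D)\le q\,r^K\mu_B(D)=r^K\pi_B(|\cC_x|\ge k)\,.
\]
Finally, $\pi_B$ is $\ps$-percolation on $B$ reweighted by $q^{\cyc}\in[1,q^K]$. By~\eqref{eq:phat} and path counting, the mean cluster size in $\ps$-percolation is at most $1+\Delta\ps/(1-(\Delta-1)\ps)$. Markov's inequality completes the proof.
\end{proof}

\section{Counting and sampling from exponential tails}\label{sec:alg}

We now show that small clusters suffice for efficient algorithms, and we deduce Theorem~\ref{thm:alg}.

\begin{proposition}\label{prop:alg}
Fix rational $q\ge1$ and $w>0$, and fix $\Delta$ and $c>0$. Consider graphs $G$ of maximum degree at most $\Delta$ such that $\pi_G(|\cC_x|\ge k)\le3e^{-ck}$ for all $x$ and $k$. Then items (1) and (2) of Theorem~\ref{thm:alg} hold for these graphs.
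\end{proposition}

\subsection{A linear program for one edge}
By monotonicity, the tail bound holds for every subgraph $H$ of $G$. Fix such an $H$ and an edge $e=uv$ of $H$, and recall the states of Section~\ref{subsec:coupling}. For $s=(F,a,b)$, define
\[
Z^1(s)=\sum_{\omega\subseteq E':\ \omega|_F=a}w^{|\omega|}q^{k(\omega\cup\{e\})}\,,\qquad Z^0(s)=\sum_{\omega\subseteq E':\ \omega|_F=b}w^{|\omega|}q^{k(\omega)}\,.
\]
Let $\alpha=Z^1(\varnothing)/Z^0(\varnothing)$, so that $Z_H/Z_{H-e}=1+w\alpha$. If $s$ is finished, the sums over the remaining edges cancel in the ratio
\[
\kappa(s):=\frac{Z^0(s)}{Z^1(s)}=w^{|b|-|a|}\,q^{k(U(s),b)-1}\,,
\]
which is therefore easy to compute.

Fix an integer $\ell\ge2$, and stop the exploration at any state with $|U(s)|>\ell$. We call such states \emph{large}. The resulting tree of states has depth at most $\Delta\ell+1$, so it has $e^{O(\Delta\ell)}$ nodes. Each leaf is either large or finished.

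We introduce variables $x_s,y_s\ge0$ for the nodes of this tree, and minimize $y_\varnothing$ subject to $x_\varnothing=1$ and
\begin{align}
x_s&=x_{s_{11}}+x_{s_{10}}=x_{s_{00}}\,,\quad y_s=y_{s_{11}}=y_{s_{10}}+y_{s_{00}}&&\text{for internal nodes }s,\label{eq:flow}\\
x_s&=\kappa(s)\,y_s&&\text{for leaves $s$ that are not large.}\label{eq:leaf}
\end{align}

\begin{lemma}\label{lem:lp}
The value of this program lies in $[(1-\zeta)\alpha,\alpha]$, where $\zeta=3e^{-c\ell}/\ps$.
\end{lemma}

\begin{proof}
Let $P(s)$ be the probability that the exploration coupling reaches $s$, and set
\[
x_s=P(s)\,\frac{Z^1(\varnothing)}{Z^1(s)}\,,\qquad y_s=P(s)\,\frac{Z^1(\varnothing)}{Z^0(s)}\,.
\]
Then~\eqref{eq:leaf} is immediate, and~\eqref{eq:flow} follows from~\eqref{eq:coupling}. This feasible point has $y_\varnothing=\alpha$.

Now take any feasible point. Applying~\eqref{eq:flow} from the leaves to the root gives
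\[
\sum_{s\text{ leaf}}x_sZ^1(s)=Z^1(\varnothing)\,,\qquad\sum_{s\text{ leaf}}y_sZ^0(s)=y_\varnothing Z^0(\varnothing)\,.
\]
The first identity remains true if all the sums defining $Z^1$ are restricted to a fixed event. Choose the event that the cluster of $u$ in $\omega\cup\{e\}$ has more than $\ell$ vertices. Its probability under $\pi^1$ is at most $\pi_H(|\cC_u|>\ell)/\ps\le\zeta$, and the restriction does not change $Z^1(s)$ when $s$ is large. Hence $\sum_{s\text{ large}}x_sZ^1(s)\le\zeta Z^1(\varnothing)$.

On every other leaf, $y_sZ^0(s)=x_sZ^1(s)$ by~\eqref{eq:leaf}. It follows that $y_\varnothing Z^0(\varnothing)\ge(1-\zeta)Z^1(\varnothing)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:alg}]
Take $\ell=\lceil C\log(2n/\varepsilon)\rceil$ for a large constant $C$, so that each linear program has size $\mathrm{poly}(n/\varepsilon)$. Delete the edges of $G$ one at a time. Then $Z_G$ equals $q^n$ times a product of at most $\Delta n$ ratios $1+w\alpha$, and Lemma~\ref{lem:lp} estimates each ratio within a factor $1-\zeta$. This proves item (1), for $G$ and for all of its subgraphs.

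For item (2), start with $H=G$ and pick a vertex $x$ of $H$. The cluster of $x$ equals a given connected subgraph $(U,A)$ containing $x$ with probability
\[
q\,w^{|A|}\,Z_{H-U}/Z_H\,.
\]
Given this event, the rest of the configuration has law $\pi_{H-U}$. There are at most $2^{\Delta\ell}$ such subgraphs with $|U|\le\ell$, and their total probability is at least $1-3e^{-c\ell}$. We estimate each of these probabilities within a factor $e^{\pm\varepsilon/(10n)}$ using item (1), normalize the estimates, and sample a cluster $(U,A)$. We then replace $H$ by $H-U$ and repeat. There are at most $n$ rounds, each with total variation error at most $\varepsilon/n$. For integer $q$, coloring the clusters gives the Potts sample.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:alg}}
Let $t=\log w$. Choose $\delta\in(0,1]$ so that $t'=t+3\delta$ still corresponds to an inverse temperature below $\beta_c(q,\Delta)$, and let $\varepsilon_0=\varepsilon_0(\delta)$.

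In case (a), apply Proposition~\ref{prop:treelike} at $t'$. Choosing first $k$ and then $L$ large, we get $\psi_{t'}(k)\le\varepsilon_0/2$. By~\eqref{eq:theta}, $\Theta_{t'}(k_0)\le\varepsilon_0$ for $k_0=2k/\varepsilon_0$.

In case (b), let $\chi'$ be the constant of Theorem~\ref{thm:main} at $t'$. On the transitive graph containing $G$, the mean cluster size does not depend on the vertex. It is therefore at most $\chi'$, by Theorem~\ref{thm:main}(1) or Corollary~\ref{cor:infinite}. By monotonicity, $\E|\cC_x|\le\chi'$ on $G$ at $t'$ for every $x$. Hence $\Theta_{t'}(k_0)\le\varepsilon_0$ for $k_0=\chi'/\varepsilon_0$.

In both cases $k_0$ does not depend on $G$. Proposition~\ref{prop:boot} gives the exponential tail at $t$, and Proposition~\ref{prop:alg} gives the two algorithms.\qed

\end{document}
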